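\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wK}{\widetilde K}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
For a field $k$ and a positive integer $r$, we show that the unimodular
row $(1+z,x_1,\ldots,x_r)$ over the quadric cone
$z^2=x_1y_1+\cdots+x_ry_r$ is completable exactly when $r!\ne 0$ in $k$.
It follows that the factorial hypothesis in Suslin's problem on
polynomial rings over local rings is necessary, for every rank and every
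characteristic. By means of a secondary obstruction, we also obtain
non-free projective modules over certain quadric cones in an even number
of variables. As a consequence, Serre's problem has a negative answer, in
every positive characteristic, for the total coordinate ring of the flag
variety of any simple group of large rank. In characteristic $2$, it has
a negative answer for the Pl\"ucker ring of every Grassmannian other than
a projective space.
\end{abstract}

\title[Serre's problem for cones over flag varieties]
{Serre's problem for cones over flag varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

By the theorem of Quillen and Suslin \cite{Qu76}, \cite{Su76}, every
finitely generated projective module over a polynomial ring over a field
is free. The same holds, in all characteristics, for two large classes of
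singular rings: discrete Hodge algebras, by work of Vorst \cite{Vo83},
and normal affine monoid algebras, by work of Gubeladze \cite{Gu89}.
Here we consider Serre's problem for the coordinate rings of quadrics,
Grassmannians and other flag varieties. These include the basic
non-discrete Hodge algebras \cite{DEP82}. A Pl\"ucker ring, for instance,
has flat degenerations to rings of both of the above classes.

Cones over smooth projective varieties may have a large Grothendieck
group, see \cite{CHWW13}. But over the cone of a smooth split quadric,
all projective modules are stably free. So the question is whether
unimodular rows can be completed to invertible matrices.

This relates Serre's problem to a problem of Suslin \cite{Su77}: given a
local ring $R$ in which $r!$ is invertible, is every unimodular row of
length $r+1$ over $R[T]$ completable? Positive results under bounds on
the dimension of $R$ were obtained by Roitman \cite{Ro86} and Rao
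\cite{Ra88}. The factorial comes from the method of proof, namely, the
completion of rows of powers discovered by Swan and Towber \cite{ST75}
and by Suslin \cite{Su77}. The Hermite ring conjecture, discussed in
\cite[Chapter V]{La06}, asserts that no such hypothesis is needed.

We first determine the exact role of the factorial. Consider the ring
$$
k[x_1,\ldots,x_r,y_1,\ldots,y_r,z]/(x_1y_1+\cdots+x_ry_r-z^2)
$$
and the unimodular rows $(1+cz,x_1,\ldots,x_r)$, where $c\in k$. We show
that their kernels are all free if $r!\ne 0$ in $k$, and pairwise
non-isomorphic otherwise (Corollary \ref{odd}). Localizing at the vertex,
we find that no prime factor of $r!$ can be omitted from Suslin's
hypothesis (Corollary \ref{loc}). In particular, the Hermite ring
conjecture fails in every positive characteristic, already for a
factorial isolated hypersurface singularity.

The obstruction lies in the group $SK_1$. This group vanishes for split
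quadrics in an even number of variables, such as the Pl\"ucker quadric.
For these we use a secondary obstruction in $K_2$, which we evaluate by
means of the $J$-homomorphism. It yields an explicit non-completable row
over
$$
k[x_1,\ldots,x_n,y_1,\ldots,y_n]/(x_1y_1+\cdots+x_ny_n),
$$
where $k$ has characteristic $p$, and $n=3$ if $p=2$, while $n=p^2+p-1$
if $p$ is odd (Theorem \ref{even}). For $p=2$ this is the row
$$
(1+p_{12}p_{34},\; p_{12}p_{13},\; p_{14})
$$
over the Pl\"ucker ring of the Grassmannian of planes in $k^4$.

Quadric cones are retracts of many other cones over flag varieties. Thus,
in every positive characteristic, we obtain non-free projective modules
over the coordinate rings of suitable orthogonal Grassmannians, and over
the algebra $k[G]^U$ of any simple group $G$ of large rank. In
characteristic $2$, we obtain them for all Grassmannians that are not
projective spaces (Corollary \ref{gra}). We do not settle the case of
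ordinary Grassmannians in odd characteristic.

Several ingredients are known. The $SK_1$-invariant of a unimodular row,
and its relation to exterior powers, are due to Suslin \cite{Su82}.
Proposition \ref{kno} is a form of Kn\"orrer periodicity \cite{Kn87},
which was used to compute $K$-groups of singularities by Pavic and
Shinder \cite{PS21}. That $SK_1$ of the cone over a conic is non-zero
goes back to Srinivas \cite{Sr87}. Finally, our secondary obstruction is
an algebraic version of the $e$-invariant of Adams \cite{Ad66}.


\section{Unimodular rows and $K$-groups}

\subsection{Notation and preliminaries}

All rings are commutative, and projective modules are finitely generated.
We write $K$-groups additively, and we use the natural splitting
$K_1(R)=R^\times\oplus SK_1(R)$.

A row $v\in R^n$ is \emph{unimodular} if the corresponding linear form
$R^n\to R$ is surjective. Its kernel $P_v$ then satisfies
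$P_v\oplus R\simeq R^n$. We have $P_v\simeq P_{v'}$ if and only if
$v'=vg$ for some $g\in\GL_n(R)$. In particular, $P_v$ is free if and only
if $v$ is \emph{completable}, that is, the first row of an invertible
matrix.

We recall the $\lambda$-operations on $K_1$. For $g\in\GL_N(R)$, define
$\lambda^j(g)\in K_1(R)$ by
\begin{equation}\label{lam}
\sum_{j\ge1}\lambda^j(g)\,t^j=(1+t)^{-N}\sum_{i=1}^N[\wedge^ig]\,t^i.
\end{equation}
The right-hand side is additive in $g$, and is unchanged when $g$ is
replaced with $g\oplus1$. So the $\lambda^j$ are natural endomorphisms of
$K_1(R)$, and they preserve $SK_1(R)$. Put $\mu_j=(-1)^{j-1}\lambda^j$.
By \cite{Kr80}, $K_0(R)\oplus K_1(R)$ is a special $\lambda$-ring in
which $K_1(R)$ has square zero. Hence the Adams operations on $K_1(R)$
are $\psi^j=j\mu_j$, and
$$
\mu_i\circ\mu_j=\mu_{ij}.
$$
To any polynomial $F(L)=\sum a_jL^j\in L\bZ[L]$ we associate the
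operation $\mu_F=\sum a_j\mu_j$. Then $\mu_\ell\circ\mu_F$ is the
operation associated with $F(L^\ell)$. We denote by $\gamma^j$ the
operation associated with $L(1-L)^{j-1}$.

\begin{lemma}\label{gam}
Let $g\in\GL_N(R)$. Then $\gamma^N[g]=\sum_i(-1)^{N-i}[\wedge^ig]$.
Moreover, $\mu_F[g]=0$ whenever $F$ is divisible by $L(L-1)^N$.
\end{lemma}

\begin{proof}
Substituting $t/(1-t)$ for $t$ in (\ref{lam}) gives
$$
\sum_{j\ge1}\gamma^j[g]\,t^j=\sum_{i=1}^N[\wedge^ig]\,t^i(1-t)^{N-i}.
$$
This yields the formula for $\gamma^N[g]$, and shows that $\gamma^j[g]=0$
for $j>N$. The polynomials $L(1-L)^{j-1}$, $j>N$, span the ideal
generated by $L(L-1)^N$.
\end{proof}

We will compute these operations by comparison with topology. Let $Y$ be
a connected space having the homotopy type of a finite complex. A
homomorphism from $R$ to the ring of continuous complex functions on $Y$
induces a map
$$
K_1(R)\rightarrow[Y,\GL(\bC)]=K^{-1}(Y).
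$$
Identify $K^{-1}(Y)$ with the reduced $K$-group of the suspension of $Y$,
by clutching. Then formula (\ref{lam}) shows that this map commutes with
the $\lambda^j$, and hence with the $\mu_j$. Recall that $\psi^j$ acts on
$K^{-1}(S^{2n-1})\simeq\bZ$ by $j^n$; so $\mu_j$ acts by $j^{n-1}$.

\subsection{The torsion of a unimodular row}

The Koszul complex $K(v)$ of a unimodular row $v\in R^n$ is a
contractible complex of based free modules. So it has a Whitehead
torsion \cite{Mi66}: the class in $K_1(R)/\{\pm1\}$ of the isomorphism
$$
d+s:\wedge^{\rm odd}R^n\rightarrow\wedge^{\rm even}R^n,
$$
where $d$ is the differential and $s$ is any contracting homotopy.

\begin{definition}
For $n\ge2$, the \emph{torsion} $\tau(v)$ is the component of this class
in $SK_1(R)$.
\end{definition}

Every unimodular row of length $n$ is a specialization of the row
$(v_1,\ldots,v_n)$ over
$$
Q_n=\bZ[v_1,\ldots,v_n,w_1,\ldots,w_n]/(v_1w_1+\cdots+v_nw_n-1).
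$$
We denote the torsion of that row by $\beta_n$. The space of complex
points of $Q_n$ is homotopy equivalent to $S^{2n-1}$.

\begin{lemma}\label{uni}
Let $n\ge2$. Then $Q_n^\times=\{\pm1\}$, $K_0(Q_n)=\bZ$, and $SK_1(Q_n)$
is infinite cyclic with generator $\beta_n$. The comparison map
$SK_1(Q_n)\to K^{-1}(S^{2n-1})$ is an isomorphism.
\end{lemma}

\begin{proof}
The scheme $\Spec Q_n$ is an affine space bundle over the complement of
the zero section in $\bA^n_\bZ$. This gives its units. By homotopy
invariance and localization, it also gives
$K_j(Q_n)\simeq K_j(\bZ)\oplus K_{j-1}(\bZ)$. Thus $K_0(Q_n)=\bZ$ and
$SK_1(Q_n)\simeq\bZ$. Finally, the image of $\beta_n$ is the clutching
function of the Koszul complex on $\bC^n$, which generates
$K^{-1}(S^{2n-1})$ by \cite{ABS64}.
\end{proof}

In particular, the Whitehead torsion of $K(v)$ equals $\tau(v)$ in
$K_1(R)/\{\pm1\}$. In the next statement, the signs depend only on the
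length of the row; compare \cite{Su82}.

\begin{lemma}\label{tor}
Let $v$ be a unimodular row of length $r+1\ge2$ over $R$.

\noindent
(i) We have $\tau(vg)=\tau(v)\pm\gamma^{r+1}[g]$ for all
$g\in\GL_{r+1}(R)$.

\noindent
(ii) We have $\mu_j\tau(v)=j^r\tau(v)$ for all $j$, and
$\gamma^{r+1}\tau(v)=(-1)^rr!\,\tau(v)$.

\noindent
(iii) Let $v=(u,x_1,\ldots,x_r)$, where $x_1,\ldots,x_r$ is a regular
sequence. Then the transfer $K_1(R/(x_1,\ldots,x_r))\to K_1(R)$ sends the
class of the unit $u$ to $\pm\tau(v)$, modulo the class of $-1$.
\end{lemma}

\begin{proof}
(i) The maps $\wedge^ig$ form an isomorphism $K(vg)\to K(v)$. So the two
torsions differ by $\pm\sum(-1)^i[\wedge^ig]$, and Lemma \ref{gam}
applies. Note that $\gamma^{r+1}$ kills $R^\times$ by that lemma, and
hence takes its values in $SK_1(R)$.

(ii) The first formula holds for $\beta_{r+1}$ by Lemma \ref{uni}, and
hence in general. The second one follows, since
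$\sum_{i=0}^r(-1)^i\binom ri(i+1)^r=(-1)^rr!$.

(iii) The transfer is computed by lifting $u$ to an automorphism $h$ of a
suitable finite projective resolution of $R/(x_1,\ldots,x_r)$, and taking
the torsion $\sum(-1)^i[h_i]$ of $h$, see \cite[Chapter VIII]{Ba68}. The
torsion of a homotopy self-equivalence is invariant under homotopy, and
under conjugation by homotopy equivalences. So we may replace $h$ with
the multiplication by $u$ on the resolution $K(x_1,\ldots,x_r)$. The
torsion of this map is that of its mapping cone, which is $K(v)$.
\end{proof}

\subsection{Adding hyperbolic planes}

Let $k$ be a field, and $f\in k[z_1,\ldots,z_s]$ a non-constant
polynomial. Put
$$
B=k[z]/(f),\qquad A=k[x,y,z]/(x_1y_1+\cdots+x_ry_r-f).
$$
Then $x_r,\ldots,x_1$ is a regular sequence in $A$, with quotient
$B[y_1,\ldots,y_r]$; by symmetry, so is $x_1,\ldots,x_r$. Let
$$
\iota:K_j(B)\rightarrow K_j(B[y_1,\ldots,y_r])\rightarrow K_j(A)
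$$
be the pull-back followed by the transfer. For any $k$-algebra $R$, we
denote by $\wK_j(R)$ the cokernel of $K_j(k)\to K_j(R)$.

\begin{proposition}\label{kno}
The map $\iota$ induces isomorphisms $\wK_j(B)\simeq\wK_j(A)$ for
$j=0,1,2$.
\end{proposition}

\begin{proof}
Transfers compose, and commute with flat base change. So we may argue by
induction on $r$, and assume that $r=1$.

Let $W$ be the blow-up of $\Spec k[x,z]$ along the regularly embedded
subscheme $\Spec B$, defined by $x=f=0$. Then $W$ is the subscheme of
$\Spec k[x,z]\times\bP^1$ with equation $xY_1=fY_0$. The exceptional
divisor is $E=\bP^1_B$, and $\mathcal O(-E)=\mathcal O(1)$. By Thomason's
blow-up formula \cite[Th\'eor\`eme 2.1]{Th93}, we have
$$
K_j(W)\simeq K_j(k)\oplus K_j(B).
$$
Here $K_j(B)$ is mapped to $K_j(W)$ by pulling back to $E$, twisting by
$\mathcal O_E(-1)$, and pushing forward.

The chart $Y_0\ne0$ is $\Spec A$. On this chart, $E$ has equation $x=0$
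and $\mathcal O(1)$ is trivial. So the restriction $K_j(W)\to K_j(A)$ is
the natural map on the first summand, and $\iota$ on the second one.

The complement $D$ of this chart lies in the chart $Y_1\ne0$. The latter
is the affine space $\Spec k[z,Y_0/Y_1]$, in which $D$ is a hyperplane.
By excision and d\'evissage, the $K$-groups of $W$ with supports in $D$
are those of $k$; they are mapped to $K_j(W)$ via multiplication by
$$
[\mathcal O_D]=1-[\mathcal O(-1)]=1-[\mathcal O(E)]=-[\mathcal O_E(-1)].
$$
Thus, the localization sequence of \cite{TT90} reads
$$
K_j(k)\xrightarrow{(0,-\rho)}K_j(k)\oplus K_j(B)\rightarrow K_j(A)
\rightarrow K_{j-1}(k)\xrightarrow{(0,-\rho)}\cdots,
$$
where $\rho:K_*(k)\to K_*(B)$ is the natural map. Since $\rho$ is
injective in degrees at most $1$, our assertion follows.
\end{proof}


\section{Quadrics in an odd number of variables}

\subsection{A criterion for completability}

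We keep the preceding notation, and assume that $f$ is a polynomial in
one variable $z$. For $u\in B^\times$, choose a representative in $k[z]$
and put
$$
v(u)=(u,x_1,\ldots,x_r).
$$
Since $f\in(x_1,\ldots,x_r)A$, this row is unimodular over $A$, and it is
independent of the representative up to elementary transformations.

\begin{theorem}\label{cri}
(i) The map $u\mapsto\tau(v(u))$ induces an isomorphism
$B^\times/k^\times\simeq SK_1(A)$.

\noindent
(ii) If $P_{v(u)}\simeq P_{v(u')}$, then
$u'/u\in k^\times\cdot(B^\times)^{r!}$.

\noindent
(iii) The row $v(u)$ is completable if and only if
$u\in k^\times\cdot(B^\times)^{r!}$.
\end{theorem}

\begin{proof}
(i) Since $B$ is Artinian, $K_1(B)=B^\times$. By Proposition \ref{kno}
and Lemma \ref{tor} (iii), our map induces an isomorphism from
$B^\times/k^\times$ to $\wK_1(A)$. It takes its values in $SK_1(A)$,
which injects into $\wK_1(A)$.

(ii) By (i), every element of $SK_1(A)$ is the torsion of a row of length
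$r+1$. So $\gamma^{r+1}$ acts on $SK_1(A)$ by $\pm r!$, in view of Lemma
\ref{tor} (ii). Since $\gamma^{r+1}$ kills units, Lemma \ref{tor} (i)
shows that the class of $\tau(v)$ modulo $r!\,SK_1(A)$ is invariant under
$\GL_{r+1}(A)$. Now apply (i) again.

(iii) The condition is necessary by (ii), as $v(1)$ is completable. For
the converse, we use the following theorem of Suslin \cite{Su77}: over
any ring, if $(a_0,\ldots,a_r)$ is unimodular, then
$(a_0^{r!},a_1,\ldots,a_r)$ is completable.
\end{proof}

If $f=z^2$, then $c\mapsto1+cz$ identifies $B^\times/k^\times$ with the
additive group of $k$. Moreover, $\wK_0(B)=0$. So Theorem \ref{cri} and
Proposition \ref{kno} yield

\begin{corollary}\label{odd}
Let $A=k[x,y,z]/(x_1y_1+\cdots+x_ry_r-z^2)$. Then every projective
$A$-module is stably free. The kernels of the rows
$(1+cz,x_1,\ldots,x_r)$, $c\in k$, are all free if $r!\ne0$ in $k$.
Otherwise, they are pairwise non-isomorphic, and free only for $c=0$.
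\end{corollary}

\noindent
{\sl Example.} Let $k$ be an arbitrary ring. Then the row
$(1+z,x_1,\ldots,x_r)$ over $k[x,y,z]/(\sum x_iy_i-z^2)$ is completable
if and only if $r!$ is invertible in $k$. Indeed, necessity follows by
passing to the residue fields of $k$. Sufficiency follows from Suslin's
theorem, since $1+z\equiv(1+z/r!)^{r!}$ modulo $z^2$. In particular, for
$k=\bZ$ we obtain a non-free module for every $r\ge2$.

\subsection{Polynomial rings over local rings}

Let $A$ be as in Corollary \ref{odd}, with $r\ge2$, and let $R$ be its
local ring at the vertex. This is an isolated hypersurface singularity of
dimension $2r$, in all characteristics. It is factorial, since $x_1$ is
prime in $A$ and $A[x_1^{-1}]$ is a localization of a polynomial ring.

\begin{corollary}\label{loc}
The unimodular row $(1+Tz,x_1,\ldots,x_r)$ over $R[T]$ is completable if
and only if $r!\ne0$ in $k$.
\end{corollary}

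\begin{proof}
If $r!\ne0$, we argue as in the above example. Assume that $r!=0$, and
let $P$ be the kernel of our row over $A[T]$. By Corollary \ref{odd}, the
specializations of $P$ at $T=0$ and $T=1$ are not isomorphic, so that $P$
is not extended from $A$. By Quillen's patching theorem \cite{Qu76},
there is a maximal ideal $\fm$ of $A$ such that $P_\fm$ is not extended
from $A_\fm$, and hence is not free.

It remains to check that $\fm$ is the vertex. All the $x_i$ lie in $\fm$,
since a row with an invertible entry is completable; thus $z\in\fm$. If
some $y_i\notin\fm$, then an invertible change of the row over $A_\fm$
replaces $x_i$ with $\sum x_jy_j=z^2$. The new row contains the proper
unimodular subrow $(1+Tz,z^2)$, and hence is completable, a
contradiction.
\end{proof}


\section{Quadrics in an even number of variables}

Fix a prime $p$, and put
$$
m=p-1,\qquad
r=\begin{cases}2&\text{if }p=2,\\ p^2&\text{if $p$ is odd,}\end{cases}
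\qquad n=n(p)=m+r.
$$
Write $x=(x',x'')$, where $x'=(x_1,\ldots,x_m)$ and
$x''=(x_{m+1},\ldots,x_n)$, and likewise $y=(y',y'')$. Let
$$
q=x_1y_1+\cdots+x_ny_n,\qquad q'=x_1y_1+\cdots+x_my_m.
$$

The complex quadric $1+q'=0$ is homotopy equivalent to $S^{2m-1}$. Choose
an $r\times r$ matrix $\Phi$ over $\bZ[x',y']$ which is invertible modulo
$1+q'$, and whose restriction to this quadric generates
$\pi_{2m-1}\GL_r(\bC)\simeq\bZ$. For $p=2$ we take
$\Phi={\rm diag}(x_1,1)$. For odd $p$, the ring $\bZ[x',y']/(1+q')$ is
isomorphic to $Q_m$ and has dimension $2m<r$. By the stability theorem of
Bass \cite[Chapter V]{Ba68}, the class $\beta_m$ is represented in
$\GL_r(Q_m)$, and we take for $\Phi$ any lift of a representative.

Now consider the row of length $r+1$
$$
v=(1+q',\;x''\Phi).
$$
It is unimodular over
$$
S=\bZ[x,y,(1+q)^{-1}].
$$
Indeed, modulo the entries of $v$, the matrix $\Phi$ is invertible, so
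that $x''=0$ and $1+q=1+q'=0$. For any field $k$, the ring $S$ maps
naturally to $A=k[x,y]/(q)$. So $v$ is unimodular over $A$ as well.

\begin{theorem}\label{even}
If $k$ has characteristic $p$, then $v$ is not completable over $A$.
Thus, $A$ has a stably free module of rank $r$ which is not free.
\end{theorem}

\begin{proof}
A completion would be defined over a finitely generated subring of $k$,
and could be specialized to a finite field. So we may assume that $k$ is
finite; then $K_2(k)=0$. The argument has five steps.

\medskip

\noindent
\emph{Step 1.} We compare the $K$-groups of $S$ and $A$.

The hypersurface $1+q=0$ in $\bA^{2n}_\bZ$ is isomorphic to $\Spec Q_n$,
and $S$ has a $\bZ$-point. So localization gives
$K_j(S)\simeq K_j(\bZ)\oplus K_{j-1}(Q_n)$. Together with Lemma
\ref{uni}, this shows that $K_1(S)$ is generated by $-1$ and $1+q$,
whence $SK_1(S)=0$. It also shows that
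$$
K_2(S)=\bZ\theta\oplus K_2(S)_{\rm tors}
$$
for some $\theta$ of infinite order, and that the torsion subgroup is
generated by the symbols $\{-1,-1\}$ and $\{-1,1+q\}$.

Next we apply Proposition \ref{kno} to $B=k[x_1,y_1]/(x_1y_1)$ and to the
remaining $n-1$ pairs of variables. We have $K_1(B)=k^\times$ by the
Mayer--Vietoris sequence. Further, by a theorem of Dennis and Krusemeyer
\cite{DK79}, the map $c\mapsto\langle cx_1,y_1\rangle$ is an isomorphism
from the additive group $k$ to $K_2(B)$. Here $\langle a,b\rangle$ is the
Dennis--Stein symbol, defined whenever $1+ab$ is a unit. Therefore
$$
SK_1(A)=0,\qquad
K_2(A)=\{\iota\langle cx_1,y_1\rangle~\vert~c\in k\}\simeq k.
$$

For $c\in k^\times$, let $\sigma_c:S\to A$ send $x_i$ to $cx_i$ and $y_i$
to $y_i$; then $\sigma_1$ is the natural map. Each $\sigma_c$ kills
$K_2(S)_{\rm tors}$, since $K_2(k)=0$ and $\sigma_c(1+q)=1$. The symbol
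$\langle x_1,y_1\rangle$ is defined over $S/(x_2,\ldots,x_n)$, and may be
transferred to $K_2(S)$. As $x_2,\ldots,x_n$ is a regular sequence in
both $S$ and $A$, the base change formula \cite[3.18]{TT90} shows that
$\sigma_c$ sends this transfer to $\iota\langle cx_1,y_1\rangle$. We
conclude that
\begin{equation}\label{ktwo}
pK_2(A)=0,\quad \sigma_1(\theta)\ne0,\quad\text{and the }
\sigma_c(\theta)\text{ generate }K_2(A).
\end{equation}

\medskip

\noindent
\emph{Step 2.} We determine the homotopy class of $v$ on a sphere.

Let $\Delta=\{x\in\bC^n~\vert~|x|\le1\}\times[0,1]$, a ball with boundary
$\Sigma\simeq S^{2n}$. Define
$$
\varphi:\Delta\rightarrow\bC^{2n},\quad
(x,s)\mapsto\bigl(x,\,(e^{2\pi is}-1)\bar x\bigr).
$$
The function $1+q\circ\varphi$ equals $1$ for $s=0,1$, and $e^{2\pi is}$
for $|x|=1$. So $\varphi$ maps $\Sigma$ to the space of complex points of
$S$, and $v\circ\varphi$ restricts to a map
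$$
\alpha:\Sigma\rightarrow\bC^{r+1}-\{0\}\simeq S^{2r+1}.
$$
The zero set of $v\circ\varphi$ in $\Delta$ is the round sphere
$S^{2m-1}$ with equations $s=1/2$, $|x'|^2=1/2$, $x''=0$. It is cut out
transversally. The first entry of $v\circ\varphi$ depends only on $|x'|$
and $s$, and gives the standard framing of this sphere in
$\bC^m\times\bR$. The other entries give the standard framing of the
$x''$-directions, twisted by $\Phi$. So, by the Pontryagin--Thom
construction, the stable class of $\alpha$ is the image under the complex
$J$-homomorphism of a generator of $\pi_{2m-1}\GL(\bC)$.

By \cite{Ad66}, the complex $e$-invariant of that class is $\pm B_m/m$
modulo $\bZ$, where $B_m$ is the Bernoulli number. As $m=p-1$, this
number has $p$-adic valuation $-1$, by the von Staudt--Clausen theorem.
In terms of the mapping cone $Y$ of $\alpha$, this means the following.
Let $b\in K^{-1}(Y)\simeq\bZ^2$ be a generator coming from the top cell,
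and let $a$ be any class restricting to a generator on $S^{2r+1}$. Then
\begin{equation}\label{einv}
\mu_\ell b=\ell^nb,\qquad \mu_\ell a=\ell^ra+e\,(\ell^n-\ell^r)\,b
\end{equation}
for all $\ell$, where $e$ is a rational number of $p$-adic valuation
$-1$.

From now on, we take $\ell=7$ if $p=2$, and $\ell=p+1$ if $p$ is odd. In
both cases, $\ell^n-\ell^r=\ell^r(\ell^{p-1}-1)$ is divisible by $p$
exactly once. We put
$$
\Theta=\mu_\ell-\ell^r\,{\rm id}.
$$

\medskip

\noindent
\emph{Step 3.} We lift the relations (\ref{einv}) to algebraic
$K$-theory.

Given a surjection $C\to R$ onto a finitely generated ring, choose a
surjection $\bZ[X]\to R$ from a polynomial ring in finitely many
variables, and put $\widehat C=C\times_R\bZ[X]$. The Mayer--Vietoris
sequence for two surjections \cite[Theorem 6.4]{Mi71} yields an exact
sequence
\begin{equation}\label{mv}
K_2(C)\rightarrow K_2(R)\xrightarrow{\ \partial\ }SK_1(\widehat C)
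\rightarrow SK_1(C)\rightarrow SK_1(R).
\end{equation}
Any morphism from $C\to R$ to another such surjection $C'\to R'$ extends
to the polynomial rings. So it induces a homomorphism
$\widehat C\to\widehat{C'}$, compatible with the sequences (\ref{mv}) and
with $\Theta$.

Let $C_0$ be a polynomial ring over $\bZ$ which surjects onto $S$. Choose
$w\in S^{r+1}$ such that $\sum v_iw_i=1$. Then $(v,w)$ defines a
surjection
$$
C_1=Q_{r+1}\otimes C_0\rightarrow S.
$$
Since $SK_1(S)=0$, the class $\beta_{r+1}$ lifts to some
$\widehat\beta\in SK_1(\widehat{C_1})$. And since $\Theta\beta_{r+1}=0$
by Lemma \ref{tor} (ii), we have
$$
\Theta\widehat\beta=\partial\kappa\quad\text{for some }\kappa\in K_2(S).
$$
Likewise, since $SK_1(C_0)=0$, we have in $SK_1(\widehat{C_0})$:
$$
\Theta\partial\theta=\partial\theta'\quad\text{for some }
\theta'\in K_2(S).
$$

Attach a ball to the space of complex points of $C_1$, along
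$\varphi\vert_\Sigma$. The resulting space is homotopy equivalent to $Y$.
Moreover, the map from $\Sigma$ to the complex points of $\bZ[X]$ extends
to the ball, so that the elements of $\widehat{C_1}$ define continuous
functions on our space. We obtain a comparison map
$SK_1(\widehat{C_1})\to K^{-1}(Y)$. It sends $\widehat\beta$ to a class
$a$ as in Step 2, by Lemma \ref{uni}. For any $\xi\in K_2(S)$, it sends
$\partial\xi$ to a multiple $\deg(\xi)\,b$; this defines a homomorphism
$\deg:K_2(S)\to\bZ$.

By (\ref{einv}), the integer $\deg(\kappa)=e(\ell^n-\ell^r)$ is prime to
$p$. Hence $\deg(\theta)\ne0$, and $\kappa$ is congruent modulo torsion
to a multiple of $\theta$ by an integer prime to $p$. Using
(\ref{einv}) again, we get $\deg(\theta')=(\ell^n-\ell^r)\deg(\theta)$,
so that $\theta'\equiv(\ell^n-\ell^r)\theta$ modulo torsion. By Step 1,
it follows that
\begin{equation}\label{kap}
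\sigma_1(\kappa)\ne0,\qquad\sigma_c(\theta')=0\text{ for all }
c\in k^\times.
\end{equation}

\medskip

\noindent
\emph{Step 4.} Assume now that $v$ is the first row of some
$g\in\SL_{r+1}(A)$. Subtracting multiples of $v$ from the other rows, we
may assume that $w$ is the first column of $g^{-1}$.

Let $C_2$ be a polynomial ring over $k[\SL_{r+1}]$, equipped with a
surjection onto $A$ that sends the generic matrix $g_0$ to $g$. The first
row of $g_0$ and the first column of $g_0^{-1}$ define a map
$Q_{r+1}\to C_2$, which extends to a map $C_1\to C_2$ lying over
$\sigma_1$. We still denote by $\widehat\beta$ the image of
$\widehat\beta$ in $SK_1(\widehat{C_2})$. By Lemma \ref{tor} (i), it
lifts $\pm\gamma^{r+1}[g_0]\in SK_1(C_2)$.

By a theorem of Levine \cite{Le93}, the $K_*(k)$-algebra
$K_*(k[\SL_{r+1}])=K_*(C_2)$ is generated by the classes
$[\wedge^ig_0]$. These are mapped to $SK_1(A)=0$. As $K_2(k)=0$, the map
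$K_2(C_2)\to K_2(A)$ is zero, so that
$$
\partial:K_2(A)\rightarrow SK_1(\widehat{C_2})
$$
is injective. Thus,
$\Theta\widehat\beta=\partial\sigma_1(\kappa)\ne0$ by (\ref{kap}).

On the other hand, each $\sigma_c$ lifts to a map $C_0\to C_2$, whence
$\Theta\partial\sigma_c(\theta)=\partial\sigma_c(\theta')=0$. By
(\ref{ktwo}), $\Theta$ kills the image of $\partial$. We have shown:
\begin{equation}\label{non}
\Theta\eta\ne0\text{ for every lift }\eta\in SK_1(\widehat{C_2})
\text{ of }\pm\gamma^{r+1}[g_0].
\end{equation}

\medskip

\noindent
\emph{Step 5.} We construct a lift that contradicts (\ref{non}).

Let $N=2n+1=\dim A+2$. Since $SK_1(A)=0$, the injective stability theorem
\cite{Va69} shows that $g\oplus1\in\SL_N(A)$ is a product of elementary
matrices. So it lifts to $\SL_N(\bZ[X])$. Together with $g_0\oplus1$,
this lift defines a matrix $h\in\SL_N(\widehat{C_2})$. Put
$$
F(L)=\begin{cases}L^7(L-1)^2&\text{if }p=2,\\
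L^r(L-1)^r&\text{if $p$ is odd,}\end{cases}
\qquad\eta=\mu_F[h].
$$
Since $F\equiv L(L-1)^r$ modulo $L(L-1)^{r+1}$, Lemma \ref{gam} shows
that $\eta$ lifts $\pm\gamma^{r+1}[g_0]$. Moreover,
$\Theta\eta=\mu_H[h]$, where
$$
H(L)=F(L^\ell)-\ell^rF(L).
$$
The terms of order $r$ at $L=1$ cancel, so that $H$ is divisible by
$L(L-1)^{r+1}$ in $\bZ[L]$.

We claim that the reduction of $H$ modulo $p$ is divisible by $(L-1)^N$.
If $p=2$, then $N=7$. Modulo $2$ and $(L-1)^8=L^8-1$, we have
$F=L+L^{-1}$, which is invariant under $L\mapsto L^7=L^{-1}$. If $p$ is
odd, then $N=2p^2+2p-1\le p^3$. Modulo $p$ and
$(L-1)^{p^3}=L^{pr}-1$, we have $F=L^r(L^r-1)$ and $L^{\ell r}=L^r$. In
both cases $\ell\equiv1$ modulo $p$, and the claim follows.

Thus, we may write $H=pH_1+H_2$ in $\bZ[L]$, where $H_1$ is divisible by
$L(L-1)^{r+1}$, and $H_2$ by $L(L-1)^N$. By Lemma \ref{gam}, we have
$\mu_{H_2}[h]=0$ and $\mu_{H_1}[g_0]=0$. The latter equality means that
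$\mu_{H_1}[h]$ lies in $\partial K_2(A)$, a group killed by $p$. Hence
$$
\Theta\eta=p\,\mu_{H_1}[h]+\mu_{H_2}[h]=0,
$$
which contradicts (\ref{non}).
\end{proof}


\section{Non-free modules for flag varieties}

Let $G$ be a split, simply connected simple group over a field $k$, and
$U$ a maximal unipotent subgroup. Then $k[G]^U$ is the direct sum of the
induced modules $H^0(\lambda)$, over all dominant weights $\lambda$.
Given a set $J$ of simple roots, let $R_J(G)$ be the sum of those
$H^0(\lambda)$ such that $\lambda$ is a combination of the fundamental
weights indexed by $J$. This is the total coordinate ring of the
corresponding partial flag variety. If $J$ has one element, it is the
homogeneous coordinate ring of that variety in its minimal embedding.

For a connected subdiagram $I$ of the Dynkin diagram, we denote by $G_I$
the derived subgroup of the corresponding Levi subgroup.

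\begin{lemma}\label{ret}
If $J'\subseteq I\cap J$, then the algebra $R_{J'}(G_I)$ is a retract of
$R_J(G)$.
\end{lemma}

\begin{proof}
The subalgebra $R_{J'}(G)$ is a retract of $R_J(G)$, since the remaining
summands form an ideal. Next, restriction to the flag variety of $G_I$ is
an algebra homomorphism $R_{J'}(G)\to R_{J'}(G_I)$. By
\cite[II.5.21]{Ja03}, it maps the sum of the weight spaces
$H^0(\lambda)_{\lambda-\nu}$, $\nu\in\bZ I$, isomorphically to the
induced $G_I$-module with highest weight $\lambda$. As $\lambda$ varies,
these sums form a subalgebra, which yields a section.
\end{proof}

\begin{theorem}\label{fla}
Let $k$ have characteristic $p>0$. Then $R_J(G)$ has a stably free module
which is not free, whenever the Dynkin diagram of $G$ contains one of the
following:

\noindent
(i) a subdiagram of type $B_r$, $r\ge p$, such that the vertex of the
vector representation lies in $J$;

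\noindent
(ii) a subdiagram of type $D_{n(p)}$, such that the vertex of the vector
representation lies in $J$ (for $p=2$, this is the middle vertex of
$D_3=A_3$);

\noindent
(iii) a subdiagram of type $A_{n(p)-1}$, with both end vertices in $J$.
\end{theorem}

\begin{proof}
Let $I$ be the subdiagram, and $J'$ the set of specified vertices. In
case (i), the flag variety of $G_I$ associated with $J'$ is the split
quadric in $\bP^{2r}$. So $R_{J'}(G_I)$ is the ring of Corollary
\ref{odd}. Write $n=n(p)$. In case (ii), the flag variety is the split
quadric in $\bP^{2n-1}$; in case (iii), it is the incidence hypersurface
in $\bP^{n-1}\times\bP^{n-1}$. In both of these cases, $R_{J'}(G_I)$ is
the ring of Theorem \ref{even}.

So $R_{J'}(G_I)$ has a non-completable unimodular row. By Lemma
\ref{ret}, this row remains non-completable over $R_J(G)$.
\end{proof}

Every connected Dynkin diagram of rank at least $n(p)$ contains a
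subdiagram of type $A_{n(p)-1}$. Together with the identification
$B_2=C_2$, this gives

\begin{corollary}\label{gra}
Let $k$ have characteristic $p>0$. Each of the following rings has a
non-free projective module:

\noindent
(i) the algebra $k[G]^U$, for any $G$ of rank at least $n(p)$;

\noindent
(ii) the homogeneous coordinate ring of the Grassmannian of isotropic
$d$-planes in the split quadratic space $k^{2s+1}$, for
$1\le d\le s+1-p$;

\noindent
(iii) if $p=2$, the Pl\"ucker ring of the Grassmannian of $d$-planes in
$k^s$, for $2\le d\le s-2$, and the homogeneous coordinate ring of the
Lagrangian Grassmannian of $k^{2s}$, for $s\ge2$.

In case (iii), the module may be chosen of rank $2$.
\end{corollary}


\end{document}
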